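\documentclass[leqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\operatorname{Re}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{R}^{n+1}_+}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Ti}{T^\infty_2}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calD}{\mathcal{D}}

\begin{document}
\allowdisplaybreaks

\title[Square functions versus maximal functions]{Square functions versus non-tangential maximal functions for elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

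\begin{abstract}
We prove that the conical square function and the non-tangential maximal function have equivalent $L^p$ norms, $0<p<\infty$, for solutions of any divergence form elliptic system in the upper half-space with bounded complex coefficients independent of the transversal variable. Bounded solutions satisfy a Carleson measure estimate and a Fatou theorem.
\end{abstract}

\maketitle

\section{Introduction}

This article compares two ways of measuring a solution of an elliptic system: by its conical square function and by its non-tangential maximal function. For harmonic functions the two have equivalent $L^p$ norms \cite{BG,FS}. We show that this remains true for every system whose coefficients do not depend on the transversal variable. We begin with the setting and with what was known.

Points of $\HH$ are written $(x,t)$, and $\nabla=(\partial_0,\dots,\partial_n)$ with $\partial_0=\partial_t$. Let $A=(A_{ij}(x))_{0\le i,j\le n}$ have entries that are $m\times m$ matrices of complex measurable functions of $x\in\RR^n$ alone. We assume that $\|A\|_\infty\le\Lambda$ and that, for some $\lambda>0$,
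\begin{equation}\label{garding}
\R\iint \langle A\nabla\varphi,\nabla\varphi\rangle\,dxdt\ \ge\ \lambda\iint|\nabla\varphi|^2\,dxdt,\qquad \varphi\in C_c^\infty(\RR^{n+1};\CC^m).
\end{equation}
A \emph{solution} is a $\CC^m$-valued function $u\in W^{1,2}_{\rm loc}$ with $\dv A\nabla u=0$ in the weak sense. Solutions need not be locally bounded, so one uses averages over Whitney regions. For $K\ge2$ put
$$
W_K(x,t)=B(x,Kt)\times(t/K,Kt),\qquad [F]_K(x,t)=\Big(\fint_{W_K(x,t)}|F|^2\Big)^{1/2}.
$$
The maximal function and the conical square function of $F$ are
$$
NF(x)=\sup_{t>0}\,[F]_2(x,t),\qquad SF(x)=\Big(\iint_{|x-y|<t}|F(y,t)|^2\,\frac{dydt}{t^{n+1}}\Big)^{1/2},
$$
and its Carleson norm, with $B$ running over balls of radius $r_B$, is
$$
\|F\|_{\Ti}=\sup_B\Big(\frac1{|B|}\iint_{B\times(0,r_B)}|F|^2\,\frac{dxdt}t\Big)^{1/2}.
$$

Real symmetric equations were treated by Dahlberg, Jerison and Kenig \cite{DJK}. Symmetry was removed by Kenig, Koch, Pipher and Toro \cite{KKPT} when $n=1$, and by Hofmann, Kenig, Mayboroda and Pipher in general.

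\begin{proposition}[\cite{HKMP}]\label{propHKMP}
If $m=1$, $A$ is real and $0<p<\infty$, then $\|S(t\nabla u)\|_p\lesssim\|Nu\|_p$ for all solutions $u$ in $\HH$. The converse holds for solutions that vanish at infinity.
\end{proposition}

For complex coefficients and for systems, Auscher and Axelsson obtained one of the two inequalities.

\begin{proposition}[\cite{AA}]\label{propAA}
Let $A$ be pointwise strictly accretive and let $u$ be a solution in $\HH$ with $S(t\nabla u)\in L^2$. Then $\|N(u-c)\|_2\lesssim\|S(t\nabla u)\|_2$ for some constant $c$.
\end{proposition}

This was extended in \cite{AS,AM} to a range of $p$ that depends on $A$. The inequality $\|S(t\nabla u)\|_p\lesssim\|Nu\|_p$ is not obtained in these works, whose representation theorems for the Dirichlet problem assume control of the square function. It can be derived when the Dirichlet problem is solvable and solutions with $Nu\in L^p$ are unique, see \cite{AAM,AE1}. There are also results for block diagonal $A$ \cite{HM,AE2}, and for real symmetric constant coefficient systems on Lipschitz domains \cite{DKPV}. To our knowledge the general case has remained open, even for $p=2$ and a single complex equation. The proof of Proposition \ref{propHKMP} does not apply: it uses the theory of real equations, and also the identity $2u\nabla u=\nabla u^2$, which has no substitute for $\overline u\,\nabla u$.

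\begin{theorem}\label{main}
Let $u$ be a solution in $\HH$ and let $0<p<\infty$.
\begin{enumerate}
\item $\|S(t\nabla u)\|_p\le C\|Nu\|_p$.
\item $\|t\nabla u\|_{\Ti}\le C\|Nu\|_\infty$.
\item If $S(t\nabla u)\in L^p$, there is $c\in\CC^m$ with $\|N(u-c)\|_p\le C\|S(t\nabla u)\|_p$.
\end{enumerate}
The constants depend only on $n,m,\lambda,\Lambda$ and $p$.
\end{theorem}

\begin{corollary}\label{fatou}
Let $u$ be a solution in $\HH$ with $Nu\in L^p$ for some $0<p\le\infty$; for instance, let $u$ be bounded. Then there is a function $f$ such that $[u-f(x)]_2(x,t)\to0$ as $t\to0$, for almost every $x$.
\end{corollary}

No solvability, interior regularity or a priori finiteness is assumed. By Theorem \ref{main}, the two usual formulations of the $L^p$ Dirichlet problem, with $Nu\in L^p$ or with $S(t\nabla u)\in L^p$, have the same solutions up to constants. In particular the representation theorems of \cite{AA,AM} apply under a hypothesis on $Nu$. The results also hold above a Lipschitz graph $t=\varphi(x)$, since the map $(x,t)\mapsto(x,t+\varphi(x))$ preserves our class of coefficients.

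Our starting point is the work of Auscher, Hofmann and Martell on vertical and conical square functions \cite{AHM}. They showed, by the argument of Fefferman and Stein, that an $L^2$ square function bound and $L^2$ off-diagonal decay give a Carleson measure for bounded data, so that conical estimates escape the restrictions on $p$ that rough coefficients impose on vertical ones. They then used a Caccioppoli inequality to transfer conical estimates from one extension of a function to another.

We apply the first idea with the coefficients themselves as data. It shows that the correctors of homogenization theory, and their fluxes, are governed by a Carleson measure. Hence, outside a Carleson family of Whitney regions, $u$ is close to a solution of a \emph{constant coefficient} system. The second idea transfers to $u$ a property of such solutions: their energy at height $t$ is detected by their low frequencies at much smaller heights. Finally, a bilinear identity controls these low frequencies by $Nu$.

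We borrow from several other sources. The use of the Kato estimate for the tangential part of $A$ goes back to \cite{HKMP}. Lemma \ref{approx} uses the oscillating test functions of Murat and Tartar \cite{MT} in a compactness argument in the manner of Avellaneda and Lin \cite{AL}. Measuring homogenization by the size of a corrector and a flux corrector is an idea of \cite{GNO}. Lemma \ref{bilinear} is a local form of Dahlberg's bilinear estimate \cite{D}, whose global $L^2$ version was extended to complex coefficients in \cite{H,AAM}.

\section{Correctors and Carleson measures}

\subsection{Tent spaces}

Constants may always depend on $n,m,\lambda,\Lambda$. We write
$$
\tn{F}^2=\iint_{\HH}|F|^2\,\frac{dxdt}t,\qquad N_*F(x)=\sup_{|x-y|<t}|F(y,t)|,
$$
and $M$ for the uncentered maximal operator. We use the following standard facts, see \cite{FS,CMS}. By Fubini's theorem, $\|SF\|_2\approx\tn F$ and, with constants depending on $K$,
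\begin{equation}\label{whitney}
\tn{[F]_K}\approx\tn F,\qquad \|[F]_K\|_{\Ti}\approx\|F\|_{\Ti}.
\end{equation}
The version $S_a$ of $S$ with cones of aperture $a$ satisfies $\|S_aF\|_p\lesssim\|SF\|_p$ for $0<p<\infty$, and $\|N_*[F]_K\|_p\lesssim\|NF\|_p$ for $0<p\le\infty$. Carleson's inequality and tent space duality read
\begin{equation}\label{carleson}
\tn{\gamma F}\lesssim\|\gamma\|_{\Ti}\|N_*F\|_2,\qquad \iint|\gamma||F|\,\frac{dxdt}t\lesssim\|\gamma\|_{\Ti}\|SF\|_1.
\end{equation}

Condition \eqref{garding} implies Caccioppoli's inequality: if $u$ is a solution in $W_{2K}(z)$ and $c\in\CC^m$, then $[t\nabla u]_K(z)\le C_K[u-c]_{2K}(z)$. By difference quotients, all $t$-derivatives of a solution are solutions.

We say that a function $H$ on $\HH$ is \emph{bounded in the mean} if
$$
\sup_{x,t}\fint_{B(x,t)}|H(y,t)|^2\,dy\le C.
$$

\subsection{A Carleson measure estimate}

Let $\calL=-\dv_x\mathbf d\nabla_x$ be a system of any size on $\RR^n$, with bounded coefficients satisfying the analogue of \eqref{garding} on $\RR^n$. The solution of the Kato problem for systems \cite{AHMT}, following \cite{AHLMT} for equations, states that $\|\calL^{1/2}f\|_2\approx\|\nabla_xf\|_2$, and the same for $\calL^*$. By duality and the quadratic estimate for maximal accretive operators, it gives
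\begin{equation}\label{kato}
\tn{t(1+t^2\calL)^{-1}\dv_xg}\lesssim\|g\|_2.
\end{equation}
This is the only deep result that we use.

If $Y=(1+t^2\calL)^{-1}(f+t\dv_xg)$, then testing the equation against $e^{-c|x-\cdot|/t}Y$, with $c$ small, gives the off-diagonal bound
\begin{equation}\label{offdiag}
\int_{B(x,t)}\big(|Y|^2+|t\nabla_xY|^2\big)\,dy\lesssim\int_{\RR^n}e^{-c|x-y|/t}\big(|f|^2+|g|^2\big)\,dy.
\end{equation}
By truncation, this defines $Y$ when $f$ and $g$ are only uniformly locally in $L^2$.

\begin{lemma}\label{CM}
Let $\|g\|_\infty\le1$ and $X(\cdot,t)=t^2(1+t^2\calL)^{-1}\dv_xg$. Then $X/t$ and $\nabla_xX$ are bounded in the mean, and
$$
\|X/t\|_{\Ti}+\|\partial_tX\|_{\Ti}+\|t\nabla_x\partial_tX\|_{\Ti}\le C.
$$
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{offdiag}. For the second we argue as in \cite[Section 3.2]{AHM}. Fix a ball $B$ of radius $r$. By \eqref{kato}, the part $g\one_{2B}$ of $g$ contributes at most $C|B|$ to $\iint_{B\times(0,r)}|X/t|^2dxdt/t$. By \eqref{offdiag}, the rest contributes at most $C|B|\int_0^re^{-c'r/t}dt/t\le C|B|$. Next, $\partial_tX=2(1+t^2\calL)^{-1}(X/t)$, so that for $t<r$
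$$
\int_B\big(|\partial_tX|^2+|t\nabla_x\partial_tX|^2\big)\,dy\lesssim\int_{\RR^n}e^{-c\operatorname{dist}(y,B)/r}|X/t|^2\,dy.
$$
Integrate against $dt/t$ and use the bound for $X/t$ on translates of $B$.
\end{proof}

We now define the correctors. Write $A^*_{ij}=(A_{ji})^*$. The tangential block $(A^*_{ij})_{i,j\ge1}$ satisfies G\aa rding's inequality on $\RR^n$, as one sees by taking $\varphi=f(x)g(t/T)$ in \eqref{garding} and letting $T\to\infty$. For each $t>0$ consider the system on $\RR^n$
\begin{align}
t^{-2}\chi_k&=\sum_{i=1}^n\partial_iq_{ik},\qquad 0\le k\le n,\label{chi}\\
t^{-2}\sigma_l&=\Delta_x\sigma_l+\partial_lq,\qquad 1\le l\le n,\label{sigma}
\end{align}
where $q=(q_{ik})_{0\le i,k\le n}$ stands for
$$
q_{ik}=A^*_{ik}+\sum_{j=1}^nA^*_{ij}\partial_j\chi_k.
$$
The unknowns $\chi_k$ are $m\times m$ matrices, and the $\sigma_l$ have the size of $A$.

For a small constant $\kappa>0$ and $X=(\chi,\kappa\sigma)$, this system has the form $t^{-2}X=\dv_x(\mathbf d\nabla_xX+g)$ with $g$ bounded. The matrix $\mathbf d$ is block triangular. Its diagonal blocks are copies of the tangential block of $A^*$ and of the identity, and the other block is $O(\kappa)$. So $\mathbf d$ satisfies G\aa rding's inequality for a suitable $\kappa$, and we let $X$ be the solution given by Lemma \ref{CM}. It is to control the flux $q$ that we need the Kato estimate for systems, even when $m=1$.

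Put $q^\circ=(1-t^2\Delta_x)^{-1}q$. By \eqref{sigma},
\begin{equation}\label{qcirc}
\sigma_l=t^2\partial_lq^\circ,\qquad q^\circ=q+\sum_{l=1}^n\partial_l\sigma_l.
\end{equation}
Lemma \ref{CM} and \eqref{qcirc} show that $\chi/t$, $\sigma/t$, $\nabla_x\chi$, $q$ and $q^\circ$ are bounded in the mean, and that
\begin{equation}\label{Gamma}
\Gamma=\frac{|\chi|+|\sigma|}t+|\partial_t\chi|+|\partial_t\sigma|+t|\partial_tq|+t|\nabla q^\circ|
\quad\text{satisfies}\quad\|\Gamma\|_{\Ti}\le C.
\end{equation}
If $A(x)$ is replaced by $A(y+sx)$, then $q^\circ$ and $\Gamma$ are replaced by their values at $(y+sx,st)$.

\subsection{Approximation by constant coefficients}

Fix $C_0=C_0(n,m,\lambda,\Lambda)$ with $[q]_2\le C_0$. Let $\mathcal K$ be the set of constant matrices $A^\circ$ that satisfy \eqref{garding} and $|A^\circ|\le C_0$. By Plancherel's theorem they satisfy the Legendre--Hadamard condition
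\begin{equation}\label{LH}
\R\sum_{i,j}\xi_i\xi_j\langle A^\circ_{ij}v,v\rangle\ge\lambda|\xi|^2|v|^2,\qquad\xi\in\RR^{n+1},\ v\in\CC^m.
\end{equation}
We abbreviate $W_K(0,1)$ to $W_K$.

\begin{lemma}\label{approx}
Given $K\ge2$ and $\ep>0$, there is $\delta>0$ with the following property. Suppose that $[\Gamma]_{2K}(0,1)\le\delta$ and that $u$ is a solution in $W_{2K}$ with $\|\nabla u\|_{L^2(W_{2K})}\le1$. Then there are $A^\circ\in\mathcal K$ and a solution $u^\circ$ of $\dv A^\circ\nabla u^\circ=0$ in $W_{2K}$ such that
$$
\|q^\circ-(A^\circ)^*\|_{L^2(W_K)}+\|u-u^\circ\|_{L^2(W_K)}+\|\partial_t(u-u^\circ)\|_{L^2(W_K)}\le\ep.
$$
\end{lemma}

\begin{proof}
Suppose that the conclusion fails along a sequence of pairs $(A,u)$ for which $\Gamma\to0$ in $L^2(W_{2K})$. We omit the index of the sequence and pass to subsequences freely. We may assume that $u$ has mean zero. Then $u$ converges to some $u^\circ$, weakly in $W^{1,2}(W_{2K})$ and strongly in $L^2(W_{2K})$. Caccioppoli's inequality for $\partial_tu$ gives $\partial_tu\to\partial_tu^\circ$ in $L^2(W_K)$.

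Since $\nabla q^\circ\to0$, the matrices $q^\circ$ converge in $L^2(W_{2K})$ to a constant, which we call $(A^\circ)^*$. Since $\sigma\to0$, \eqref{qcirc} shows that $q$ converges weakly to the same constant. Hence $|A^\circ|\le C_0$.

For $\varphi\in C_c^\infty(W_{2K};\CC^m)$ put $\tilde\varphi=\varphi+\sum_{k=0}^n\chi_k\partial_k\varphi$. These functions are bounded in $W^{1,2}$ and converge to $\varphi$ in $L^2$. As $\chi$ and $\partial_t\chi$ tend to $0$, we have $A^*\nabla\tilde\varphi-q\nabla\varphi\to0$ in $L^2$. By \eqref{chi},
$$
\dv(q\nabla\varphi)=\sum_k(\partial_tq_{0k}+t^{-2}\chi_k)\partial_k\varphi+\sum_{i,k}q_{ik}\partial_i\partial_k\varphi,
$$
which converges weakly in $L^2$ to $\dv((A^\circ)^*\nabla\varphi)$. So, for any sequence $v$ that is bounded in $W^{1,2}(W_{2K})$ and converges in $L^2$ to $v^\circ$, an integration by parts gives
$$
\iint\langle A\nabla v,\nabla\tilde\varphi\rangle\longrightarrow\iint\langle A^\circ\nabla v^\circ,\nabla\varphi\rangle.
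$$
Taking $v=u$ shows that $\dv A^\circ\nabla u^\circ=0$. Taking $v=\tilde\varphi$ and using weak lower semicontinuity shows that $A^\circ$ satisfies \eqref{garding} for $\varphi$ supported in $W_{2K}$, hence for all $\varphi$ by scaling. Thus the conclusion holds far enough along the sequence, a contradiction.
\end{proof}

\subsection{A bilinear identity}

\begin{lemma}\label{bilinear}
There are matrix-valued functions $\gamma$ and $H$, with $\|\gamma\|_{\Ti}\le C$ and $H$ bounded in the mean, such that
$$
\iint\langle\partial_tu,\phi\rangle\,dxdt=\iint\langle\nabla u,\gamma\phi+tH\nabla\phi\rangle\,dxdt
$$
for all solutions $u$ in $\HH$ and all Lipschitz $\phi$ with compact support in $\HH$.
\end{lemma}

\begin{proof}
We first construct an approximate inverse of $q^\circ_{00}$. Fix $0\le\varrho\in C_c^\infty(W_2)$ with integral $1$ and put
$$
\beta(x,t)=\iint q^\circ_{00}(x+ty,ts)\varrho(y,s)\,dyds.
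$$
Then $|\beta|\le C$ and $t|\nabla\beta|\lesssim[\Gamma]_2$. Apply Lemma \ref{approx} with $K=2$ and $u=0$, and use \eqref{LH}. We find $\delta_0>0$ such that $\R\beta\ge\lambda/2$ at all points where $[\Gamma]_4\le\delta_0$. Let $\Theta$ be a smooth compactly supported map on $m\times m$ matrices that coincides with inversion on $\{|\beta|\le C,\ \R\beta\ge\lambda/2\}$, and put $\alpha=\Theta(\beta)$. Then
$$
|\alpha|\le C,\qquad t|\nabla\alpha|+|\beta\alpha-I|\lesssim[\Gamma]_4.
$$
With Poincar\'e's inequality for $q^\circ$, this gives
\begin{equation}\label{alpha}
[q^\circ_{00}\alpha-I]_2(z)+\sup_{W_2(z)}t|\nabla\alpha|\lesssim[\Gamma]_{10}(z),\qquad z\in\HH.
\end{equation}

Put $\psi=\alpha\phi$, let $s_l$ be the $(0,0)$ block of $\sigma_l$, and define
$$
\Phi=(t+\chi_0)\psi,\qquad Z_l=(tq_{l0}+s_l)\psi,\qquad Y=\Big(-\sum_{l=1}^n\partial_lZ_l,\ \partial_tZ_1,\dots,\partial_tZ_n\Big).
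$$
The function $\Phi$ is in $W^{1,2}$. The field $Y$ is divergence free, and it is in $L^2$ by \eqref{chi}. Both have compact support. Therefore
\begin{equation}\label{test}
\iint\langle\nabla u,A^*\nabla\Phi-Y\rangle\,dxdt=0.
\end{equation}

The function $h=1+|q|+(|\chi|+|\sigma|)/t$ is bounded in the mean. Write $\equiv$ for equality up to linear expressions in $\psi$ with coefficients $O(\Gamma)$, and in $t\nabla\psi$ with coefficients $O(h)$. The product rule and \eqref{chi} give
$$
(A^*\nabla\Phi)_i\equiv q_{i0}\psi\ \ (0\le i\le n),\qquad Y_0\equiv-\sum_l(\partial_ls_l)\psi,\qquad Y_l\equiv q_{l0}\psi\ \ (1\le l\le n).
$$
By \eqref{qcirc}, $A^*\nabla\Phi-Y\equiv(q^\circ_{00}\psi,0,\dots,0)$. Substituting $\psi=\alpha\phi$, we obtain
$$
A^*\nabla\Phi-Y=(\phi,0,\dots,0)-\gamma\phi-tH\nabla\phi,
$$
where $|H|\lesssim h$ and $|\gamma|\lesssim\Gamma+|q^\circ_{00}\alpha-I|+h\,t|\nabla\alpha|$. By \eqref{alpha}, $[\gamma]_2\lesssim[\Gamma]_{10}$. The lemma follows from \eqref{whitney}, \eqref{Gamma} and \eqref{test}.
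\end{proof}

\section{Square functions and maximal functions of solutions}

Throughout this section $u$ is a solution in $\HH$. We fix a smooth nondecreasing function $\theta$ with $\theta=0$ on $[0,1/2]$ and $\theta=1$ on $[1,\infty)$. We first prove an $L^2$ estimate on sawtooth regions, then deduce (1) and (2) of Theorem \ref{main}. The converse inequalities come last.

\subsection{An estimate on sawtooth regions}\label{sec:saw}

\begin{proposition}\label{saw}
Let $E\subset\RR^n$ be compact and nonempty, $d(x)=\operatorname{dist}(x,E)$ and $b>0$. Put $U=(|u|+t|\nabla u|)\one_{\{d(x)\le2t\le4b\}}$. Then
$$
\iint_{d(x)<t<b}|t\nabla u|^2\,\frac{dxdt}t\le C\|NU\|_2^2.
$$
\end{proposition}

We need some preparation. For $0<a<b$ put
$$
d_a=\max(a,d),\qquad\Psi(x,t)=\theta\big(t/d_a(x)\big)\,\theta(b/t),\qquad w=\Psi u,\qquad G=t\nabla w,
$$
and write $G_\parallel=t\nabla_xw$. The function $\Psi$ is Lipschitz, has compact support in $\HH$, and equals $1$ where $d_a\le t\le b$. Also $|w|+|G|\lesssim U$ and $\tn G<\infty$. It suffices to prove that $\tn G\le C\|NU\|_2$ with $C$ independent of $a$.

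We have $t|\nabla\Psi|\lesssim\one_\Sigma$, where $\Sigma=\{d_a/2\le t\le d_a\}\cup\{b\le t\le2b\}$. Let $\Sigma_K$ be the set of $z$ such that $W_K(z)$ meets $\Sigma$. Then
\begin{equation}\label{Sigma}
\|\one_{\Sigma_K}\|_{\Ti}\le C_K.
\end{equation}
Indeed, each $(y,s)\in\Sigma$ is the center of a ball of radius $s/8$ contained in $\Sigma'=\{d_a/4\le t\le2d_a\}\cup\{b/2\le t\le4b\}$. So $\one_{\Sigma_K}\le C_K[\one_{\Sigma'}]_{2K}$, while $\int\one_{\Sigma'}(x,t)\,dt/t\le C$ for every $x$.

Let $0<\eta<1$. Since $ds/s$ has infinite mass on $(0,\eta)$, we can choose a real $\nu\in C_c^\infty(0,\eta)$ such that
\begin{equation}\label{nu}
\int_0^\infty s\nu(s)^2\,ds=1,\qquad|s\nu(s)|\le\eta.
\end{equation}
Put $\mu(s)=\int_s^\infty r\nu(r)^2dr$. Thus $\mu$ decreases slowly from $1$ to $0$ and vanishes beyond $\eta$. We denote by $\mu_t$ and $\nu_t$ the Fourier multipliers in $x$ with symbols $\mu(t|\xi|)$ and $\nu(t|\xi|)$, acting at height $t$. Their kernels are dilates of Schwartz functions that depend on $\eta$. Below, $C$ is independent of $\eta$ while $C_\eta$ is not.

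The next lemma is proved in Section \ref{sec:proof}.

\begin{lemma}\label{freq}
For every $0<\eta<1$,
\begin{align}
\tn G&\le C\,\tn{\nu_tG_\parallel}+C_\eta\|NU\|_2,\label{observe}\\
\tn{\mu_tG}&\le C\eta\,\tn G+C_\eta\|NU\|_2.\label{small}
\end{align}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{saw}]
Put $\phi=\mu_tw$. The map $t\mapsto w(\cdot,t)$ is Lipschitz into $L^2(\RR^n)$ and has compact support in $(0,\infty)$, so $\phi$ is Lipschitz. We integrate in $t$ the derivative of $\int\mu(t|\xi|)|\widehat w(\xi,t)|^2d\xi$. Since $\mu'(s)=-s\nu(s)^2$, we get
\begin{equation}\label{ito}
\tn{\nu_tG_\parallel}^2=2\R\iint\langle\partial_tw,\phi\rangle\,dxdt.
\end{equation}
By Lemma \ref{bilinear} applied to $\Psi\phi$, the integral on the right equals
$$
\iint\langle u\,\partial_t\Psi,\phi\rangle\,dxdt+\iint\langle\nabla u,\gamma\Psi\phi+tH\nabla(\Psi\phi)\rangle\,dxdt.
$$
Its modulus is therefore at most
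\begin{equation}\label{terms}
C\,\tn{\one_\Sigma U}\,\tn{\one_\Sigma(1+|H|)\phi}+\tn{t\Psi\nabla u}\big(\tn{\gamma\phi}+\tn{tH\nabla\phi}\big).
\end{equation}

We estimate each factor. By \eqref{whitney}, \eqref{carleson} and \eqref{Sigma},
$$
\tn{\one_\Sigma U}\lesssim\tn{\one_{\Sigma_2}[U]_2}\lesssim\|NU\|_2,\qquad\text{hence}\qquad\tn{t\Psi\nabla u}\le\tn G+C\|NU\|_2.
$$
The fundamental theorem of calculus in $t$ gives
$$
\fint_{B(y,t)}|w(\cdot,t)|\lesssim[w]_2(y,t)+[G]_2(y,t)\lesssim NU(y).
$$
It follows that $N_*\phi\le C_\eta M(NU)$. Since $[\one_\Sigma(1+|H|)]_2\lesssim\one_{\Sigma_2}$, Carleson's inequality yields
$$
\tn{\one_\Sigma(1+|H|)\phi}+\tn{\gamma\phi}\le C_\eta\|NU\|_2.
$$

Finally, $\nabla\phi(\cdot,t)$ has spectrum in $|\xi|\le1/t$. So $|\nabla\phi|^2$ is bounded by its convolution in $x$ with $Ct^{-n}(1+|x|/t)^{-n-1}$. As $H$ is bounded in the mean, $\tn{tH\nabla\phi}\le C\tn{t\nabla\phi}$. The field $t\nabla\phi$ differs from $\mu_tG$ only in its $t$-component, by a term with Fourier transform $-(t|\xi|)^2\nu(t|\xi|)^2\widehat w$. Hence, by \eqref{nu},
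$$
\tn{t\nabla\phi}\le\tn{\mu_tG}+\eta\,\tn{\nu_tG_\parallel}.
$$

We insert these bounds and \eqref{small} in \eqref{ito} and \eqref{terms}:
$$
\tn{\nu_tG_\parallel}^2\le C\big(\tn G+\|NU\|_2\big)\big(\eta\tn G+\eta\tn{\nu_tG_\parallel}+C_\eta\|NU\|_2\big).
$$
Young's inequality gives $\tn{\nu_tG_\parallel}^2\le C\eta\tn G^2+C_\eta\|NU\|_2^2$. By \eqref{observe}, $\tn G^2$ satisfies a bound of the same form. We conclude by fixing $\eta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{main}, parts (1) and (2)}

Put
$$
u^*(x)=\sup_{t>0}\big[\,|u|+t|\nabla u|\,\big]_8(x,t).
$$
This function is lower semicontinuous, and $\|u^*\|_p\lesssim\|Nu\|_p$ for $0<p\le\infty$ by Caccioppoli's inequality. Let $B$ be a closed ball of radius $b$, let $\tau>0$, and suppose that $E=B\cap\{u^*\le\tau\}$ is not empty.

Define $U$ as in Proposition \ref{saw}. If $W_2(x,t)$ meets $\{(y,s):d(y)\le2s\le4b\}$, then $d(x)<6t<24b$, so $W_2(x,t)\subset W_8(x',t)$ for some $x'\in E$. Hence $NU\lesssim\tau\one_{\{d\le24b\}}$, and Proposition \ref{saw} gives
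\begin{equation}\label{local}
\iint_{d(x)<t<b}|t\nabla u|^2\,\frac{dxdt}t\le C\tau^2|B|.
\end{equation}
The choice $\tau=\|u^*\|_\infty$ proves (2).

For (1) we use the good-$\lambda$ method of \cite{BG}. Assume that $Nu\in L^p$ and let $F=t\nabla u\,\one_{\{a<t<1/a\}}$. Then $SF\le C_au^*$ belongs to $L^p$. Let $Q$ be a Whitney cube of the open set $\{S_2F>\tau\}$. There are $b\approx\operatorname{diam}Q$ and a point $x'$ with $S_2F(x')\le\tau$ and $Q\subset B(x',b)$. For $x\in Q$, the part above height $b$ of the cone at $x$ lies in the cone of aperture $2$ at $x'$. Thus
$$
SF(x)\le\tau+S(F\one_{\{t<b\}})(x).
$$
By Fubini's theorem and \eqref{local} at level $\ep\tau$, the integral of $S(F\one_{\{t<b\}})^2$ over $Q\cap\{u^*\le\ep\tau\}$ is at most $C\ep^2\tau^2|Q|$. Chebyshev's inequality and summation over $Q$ give
$$
|\{SF>2\tau,\ u^*\le\ep\tau\}|\le C\ep^2|\{S_2F>\tau\}|.
$$
Integrating against $\tau^{p-1}d\tau$, we obtain $\|SF\|_p^p\le C\ep^2\|SF\|_p^p+C\ep^{-p}\|u^*\|_p^p$. We fix $\ep$ small and let $a\to0$. \qed

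\subsection{Converse inequalities}

In this subsection $\psi_t(x)=t^{-n}\psi(x/t)$. We fix an even function $\rho\in C_c^\infty(B(0,1))$ with integral $1$, and put $\theta_{r,r'}(t)=\theta(t/r)-\theta(t/r')$.

\begin{lemma}\label{synth}
Let $\psi\in C_c^\infty(B(0,1))$ have integral zero, let $H$ be bounded in the mean, and let $\|\gamma\|_{\Ti}\le C$. Define
$$
\calT F(x)=\sup_{r<r'}\Big|\int_0^\infty\theta_{r,r'}(t)\,\psi_t*(HF)(x,t)\,\frac{dt}t\Big|+\iint_{|x-y|<t}|\gamma||F|\,\frac{dydt}{t^{n+1}},
$$
where the convolution is in $x$. Then $\|\calT F\|_p\lesssim\|SF\|_p$ for $0<p<\infty$.
\end{lemma}

\begin{proof}
By Fatou's lemma we may assume that $F$ has compact support in $\HH$.

Let first $1<p<\infty$. By \eqref{carleson}, the integral of the second term against a function $g\ge0$ is bounded by
$$
C\iint|\gamma||F|\Big(\fint_{B(y,t)}g\Big)\frac{dydt}t\lesssim\int SF\cdot Mg\lesssim\|SF\|_p\|g\|_{p'}.
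$$
For the first term, put $\pi=\int_0^\infty\psi_t*(HF)\,dt/t$ and $\check\psi(x)=\psi(-x)$. Averaging over cones gives
$$
\Big|\int\pi g\Big|\lesssim\int SF\cdot S\big(|H|\,\check\psi_t*g\big).
$$
As $H$ is bounded in the mean, Sobolev's inequality on the balls $B(x,t)$ bounds the last factor by $C\sum_{|\alpha|\le n}S((\partial^\alpha\check\psi)_t*g)$. These are classical square functions, bounded on $L^{p'}$. Hence $\|\pi\|_p\lesssim\|SF\|_p$.

The kernel $\theta(t/r)\psi_t-\rho_r*\psi_t$ is supported in $B(0,2R)$ and bounded by $C\min(t/r,r/t)R^{-n}$, where $R=\max(r,t)$. Let $f(y,t)^2=\fint_{B(y,t)}|F(\cdot,t)|^2$. Then
$$
\fint_{B(x,2R)}|HF|(\cdot,t)\lesssim\fint_{B(x,3R)}f(\cdot,t),\qquad\int_s^{2s}f(y,t)\,\frac{dt}t\lesssim SF(y).
$$
Summing over dyadic ranges of $t/r$, we obtain
$$
\Big|\int_0^\infty\theta(t/r)\,\psi_t*(HF)(x,t)\,\frac{dt}t-\rho_r*\pi(x)\Big|\lesssim M(SF)(x).
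$$
So the first term of $\calT F$ is at most $C(M\pi+M(SF))$, which settles the case $p>1$.

For $p\le1$ we follow the proof of \cite[Proposition 2.1(b)]{AHM}. Let $O=\{SF>\tau\}$, let $E=\{M\one_O\le1/2\}$, and let $\Omega$ be the union of the cones with vertex in $E$. On $E$ we have $\calT F=\calT(F\one_\Omega)$. If $(y,t)\in\Omega$, at least half of $B(y,t)$ lies outside $O$. The case $p=2$ and Fubini's theorem give
$$
|\{\calT F>\tau\}|\lesssim|O|+\tau^{-2}\tn{F\one_\Omega}^2\lesssim|O|+\tau^{-2}\int_{\{SF\le\tau\}}(SF)^2.
$$
It remains to integrate against $\tau^{p-1}d\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (3)]
Let $F=t\nabla u$, let $u_{x,r}$ be the mean of $u$ over $W_2(x,r)$, and put $v(x,t)=\rho_t*u(\cdot,t)(x)$. By Poincar\'e's inequality, $u_{x,r}$ differs from $\int r^{-1}\theta'(t/r)v(x,t)\,dt$ by $O([F]_2(x,r))$. Hence
$$
|u_{x,r}-u_{x,r'}|\le\Big|\int_0^\infty\theta_{r,r'}(t)\,\partial_tv(x,t)\,dt\Big|+C[F]_2(x,r)+C[F]_2(x,r').
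$$
We have $\partial_tv=\rho_t*\partial_tu-\sum_{j\ge1}(y_j\rho)_t*\partial_ju$, and the functions $y_j\rho$ have integral zero.

To the term $\rho_t*\partial_tu$ we apply Lemma \ref{bilinear}, with $\phi(y,t)$ equal to $\theta_{r,r'}(t)\rho_t(x-y)$ times a constant vector. Each component of $t\nabla_{y,t}(\rho_t(x-y))$ has the form $\psi_t(x-y)$, with $\psi\in C_c^\infty(B(0,1))$ of integral zero. The term in which the derivative falls on $\theta_{r,r'}$ is again $O([F]_2(x,r)+[F]_2(x,r'))$. So there are finitely many operators $\calT_j$ as in Lemma \ref{synth} such that
\begin{equation}\label{osc}
|u_{x,r}-u_{x,r'}|+[u-u_{x,r}]_2(x,r)\lesssim NF(x)+\sum_j\calT_jF(x).
\end{equation}
Since $NF\lesssim S_4F$, the right hand side has $L^p$ norm at most $C\|SF\|_p$.

Finally, $[F]_K(x,r)\le C_Kr^{-n/p}\|SF\|_p$. By Poincar\'e's inequality, $u_{x,r'}$ converges as $r'\to\infty$ to a constant $c$ that does not depend on $x$. Letting $r'\to\infty$ in \eqref{osc} proves (3).
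\end{proof}

\begin{proof}[Proof of Corollary \ref{fatou}]
Fix $R\ge1$ and $0<\tau<1$. For $|x|<R$ and $r,r'<\tau$, the proof of \eqref{osc} uses only
$$
F_\tau=t\nabla u\,\one_{\{|y|<R+2,\ t<2\tau\}},
$$
so \eqref{osc} holds with $F_\tau$ in place of $F$. By Theorem \ref{main} and dominated convergence, $SF_\tau\to0$ as $\tau\to0$, in $L^p$ if $p<\infty$ and in $L^2$ if $p=\infty$. The supremum over $r,r'<\tau$ of the left hand side of \eqref{osc} decreases as $\tau\downarrow0$. By Lemma \ref{synth} it tends to $0$ for almost every $x\in B(0,R)$.
\end{proof}

\section{Proof of Lemma \ref{freq}}\label{sec:proof}

We prove the two inequalities for constant coefficients, transfer them to large Whitney regions on which $\Gamma$ is small, and then average over all such regions.

\subsection{Constant coefficients}

Let $A^\circ\in\mathcal K$. Let $F=(F_0,F_\parallel)$ be smooth with compact support in $\HH$ and values in $(\CC^m)^{n+1}$, and put
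$$
\calD F=\big(\dv A^\circ F,\ (\partial_iF_j-\partial_jF_i)_{0\le i,j\le n}\big).
$$
We claim that
\begin{align}
\tn{tF}&\le C\,\tn{t\nu_tF_\parallel}+C_\eta\tn{t^2\calD F},\label{c1}\\
\tn{t\mu_tF}&\le C\eta\,\tn{tF}+C\,\tn{t^2\calD F}.\label{c2}
\end{align}

Take the Fourier transform in $x$. By Plancherel's theorem and the change of variable $t\mapsto t/|\xi|$, it suffices to consider one frequency $\xi$ with $|\xi|=1$. Let $f(t)=\widehat F(\xi,t)$ and $g(t)=|\widehat{\calD F}(\xi,t)|$. For $j,k\ge1$, the quantities
\begin{equation}\label{ode}
(A^\circ f)_0'+i\sum_{l\ge1}\xi_l(A^\circ f)_l,\qquad f_j'-i\xi_jf_0,\qquad\xi_jf_k-\xi_kf_j
\end{equation}
are $O(g)$. Since $A^\circ_{00}$ is invertible by \eqref{LH}, we have $|f'|\lesssim|f|+g$. Gronwall's lemma gives $|f(t)|\lesssim\|f\|_{L^2(1,2)}+\int_t^2g$ for $t\le1$. By Hardy's inequality, for $0<s\le1$,
\begin{equation}\label{near}
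\int_0^st|f|^2\,dt\lesssim s^2\int_1^2|f|^2\,dt+\int_0^\infty t^3g^2\,dt.
\end{equation}
The case $s=\eta$ proves \eqref{c2}.

Next put $v=-i\sum_{j\ge1}\xi_jf_j$. By \eqref{ode}, $f=(v',i\xi v)+O(g)$. On $(s,\infty)$ let
$$
z(t)=v(t)-v(s)e^{s-t},\qquad Z=(z',i\xi z),
$$
so that $f=Z+O(g+|v(s)|e^{s-t})$. As $z(s)=0$, we may extend $z$ by zero. Then \eqref{LH} and Plancherel's theorem in $t$ give $\lambda\|Z\|_2^2\le\R\int\langle A^\circ Z,Z\rangle$. An integration by parts and \eqref{ode} give $|\int_s^\infty\langle A^\circ f,Z\rangle|\lesssim\int_s^\infty g|z|$. Hence
$$
\int_s^\infty|f|^2\,dt\lesssim|f_\parallel(s)|^2+\int_s^\infty g^2\,dt.
$$

The same inequality applies to $(t-s)f$, which vanishes at $s$, with $(t-s)g+|f|$ in place of $g$. Adding the two, we obtain for $0<s\le1$
$$
\int_s^\infty t|f|^2\,dt\lesssim|f_\parallel(s)|^2+\int_s^\infty(1+t^2)g^2\,dt.
$$
Together with \eqref{near}, this gives
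$$
\int_0^\infty t|f|^2\,dt\lesssim|f_\parallel(s)|^2+s^{-3}\int_0^\infty t^3g^2\,dt.
$$
Integrating against the probability measure $s\nu(s)^2ds$ proves \eqref{c1}.

\subsection{A local estimate}

For a bounded function $f$ put $f^\sharp(z)=\sup_{W_{24}(z)}|f|$. Suppose that $v_1$ and $v_2$ are in $W^{1,2}$ near the support of $f^\sharp$, and that $v_1$ is a solution there, either for $A$ or for some $A^\circ\in\mathcal K$. Then
\begin{equation}\label{compare}
\tn{f\,t\nabla v_1}\le C\,\tn{f^\sharp\,t\nabla v_2}+C\,\tn{f^\sharp(v_1-v_2)}.
\end{equation}
Indeed, the inequalities of Caccioppoli and Poincar\'e give $[t\nabla v_1]_2\lesssim[t\nabla v_2]_4+[v_1-v_2]_4$. Moreover $\sup_{W_2(z)}|f|\le f^\sharp$ everywhere on $W_4(z)$. It remains to use \eqref{whitney}.

Let $\ep>0$. We choose a cut-off function that varies slowly:
$$
\zeta(x,t)=c\,\zeta_1\Big(\frac{\log t}T\Big)\,\zeta_2\Big(\frac x{Te^T}\Big).
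$$
Here $\zeta_1\in C_c^\infty(-1,1)$ and $\zeta_2\in C_c^\infty(B(0,1))$ are fixed nonzero real functions, $T$ is large, and $c$ is such that $\tn\zeta=1$. Then $c^{-2}\approx T(Te^T)^n$ and $t|\nabla\zeta|\lesssim c/T$. The function $\zeta^{\sharp\sharp}$ is supported where $|\log t|\le T+C$ and $|x|\le CTe^T$. So $\tn{(t\nabla\zeta)^{\sharp\sharp}}\lesssim1/T$.

We fix $T$ large, then $K$ such that $W_K$ contains the support of $\zeta^{\sharp\sharp}$, and then $c'>0$ small, so that
$$
\omega=(t\nabla\zeta)^{\sharp\sharp}+c'\one_{W_{2K}}\qquad\text{satisfies}\qquad\tn\omega\le\ep.
$$

We claim that there is $\delta=\delta(\eta,\ep)>0$ with the following property. If $[\Gamma]_{2K}(0,1)\le\delta$ and $w$ is a solution in $W_{2K}$, then $G=t\nabla w$ satisfies
\begin{align}
\tn{\zeta G}&\le C\,\tn{\nu_t(\zeta G_\parallel)}+C_\eta\tn{\omega G},\label{l1}\\
\tn{\mu_t(\zeta G)}&\le C\eta\,\tn{\zeta G}+C\,\tn{\omega G}.\label{l2}
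\end{align}
Here $C$ and $C_\eta$ do not depend on $\ep$.

To see this, take $A^\circ$ and $w^\circ$ from Lemma \ref{approx}, after normalizing $w$, and put $F=\zeta\nabla w^\circ$. This function is smooth by elliptic regularity. Since $\omega\ge c'$ on $W_{2K}$, we can choose $\delta$ so that the $L^2(W_K)$ norms of $w-w^\circ$ and $\partial_t(w-w^\circ)$ are as small a multiple of $\tn{\omega G}$ as we wish.

We have $|\calD F|\lesssim|\nabla\zeta||\nabla w^\circ|$ and $\zeta^\sharp\le|\zeta|+C(t\nabla\zeta)^\sharp$. We apply \eqref{compare} first with $f=(t\nabla\zeta)^\sharp$ and $v_1=w^\circ$, and then twice with $f=\zeta$. For small $\delta$ this gives
$$
\tn{t^2\calD F}\lesssim\tn{(t\nabla\zeta)^\sharp\,t\nabla w^\circ}\lesssim\tn{\omega G},
$$
$$
\tn{\zeta G}\lesssim\tn{tF}+\tn{\omega G},\qquad\tn{tF}\lesssim\tn{\zeta G}+\tn{\omega G}.
$$

The difference $\zeta G-tF$ has the components
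$$
t\zeta\,\partial_t(w-w^\circ)\qquad\text{and}\qquad t\nabla_x\big(\zeta(w-w^\circ)\big)-t(\nabla_x\zeta)(w-w^\circ).
$$
The operators $\mu_t$, $\nu_t$, $\mu_tt\nabla_x$ and $\nu_tt\nabla_x$ are bounded on $L^2$, uniformly in $t$. Decreasing $\delta$ if necessary, we get
$$
\tn{\mu_t(\zeta G-tF)}+\tn{\nu_t(\zeta G-tF)}\le\tn{\omega G}.
$$
Now \eqref{l1} and \eqref{l2} follow from \eqref{c1} and \eqref{c2}.

\subsection{Averaging}

We return to $w=\Psi u$ and $G=t\nabla w$ as in Section \ref{sec:saw}. For $z=(y,s)\in\HH$ and a function $f$ on $\HH$ put
$$
f_z(x,t)=f\Big(\frac{x-y}s,\frac ts\Big),\qquad dz=\frac{dyds}{s^{n+1}}.
$$
A change of variables gives $\int|f_z(x,t)|^2dz=\tn f^2$ at every point $(x,t)$. This is a smooth form of the averaging over cones used in \cite{AHM}. In particular, for any $V$,
\begin{equation}\label{average}
\int\tn{\zeta_zV}^2\,dz=\tn V^2,\qquad\int\tn{\omega_zV}^2\,dz\le\ep^2\tn V^2.
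\end{equation}

The same identity applied to $t\nabla_x\zeta$ gives
$$
\|\zeta_z(x,t)-\zeta_z(x',t)\|_{L^2(dz)}\le\ep|x-x'|/t.
$$
Let $P_t$ be $\mu_t$ or $\nu_t$. Its kernel is a dilate of a Schwartz function, so the inequalities of Minkowski and Young yield
\begin{equation}\label{commutator}
\int\tn{P_t(\zeta_zV)-\zeta_zP_tV}^2\,dz\le C_\eta\ep^2\tn V^2.
\end{equation}

Let $\mathcal B=\{[\Gamma]_{2K}>\delta\}\cup\Sigma_{2K}$. If $z\notin\mathcal B$, then $\Psi$ is constant on $W_{2K}(z)$, so $w$ is a solution there. By translation and dilation, \eqref{l1} and \eqref{l2} hold with $\zeta_z$ and $\omega_z$ in place of $\zeta$ and $\omega$.

If $z\in\mathcal B$, we use only that
$$
\tn{\mu_t(\zeta_zG)}\le\tn{\zeta_zG}\le C_\ep s^{n/2}[G]_K(z).
$$
Now $\one_{\mathcal B}\le\delta^{-1}[\Gamma]_{2K}+\one_{\Sigma_{2K}}$, so $\|\one_{\mathcal B}\|_{\Ti}\le C_{\eta,\ep}$ by \eqref{Gamma} and \eqref{Sigma}. By Carleson's inequality and $|G|\lesssim U$,
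$$
\int_{\mathcal B}\tn{\zeta_zG}^2\,dz\le C_\ep\tn{\one_{\mathcal B}[G]_K}^2\le C_{\eta,\ep}\|NU\|_2^2.
$$

We square the local estimates, integrate in $z$, and use \eqref{average} and \eqref{commutator}. The result is
\begin{align*}
\tn G^2&\le C\,\tn{\nu_tG_\parallel}^2+C_\eta\ep^2\tn G^2+C_{\eta,\ep}\|NU\|_2^2,\\
\tn{\mu_tG}^2&\le(C\eta^2+C_\eta\ep^2)\tn G^2+C_{\eta,\ep}\|NU\|_2^2.
\end{align*}
Since $\tn G$ is finite, choosing $\ep$ with $C_\eta\ep^2\le\eta^2/2$ proves \eqref{observe} and \eqref{small}. \qed

\end{document}
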